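\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Scalar curvature at infinity and simplicial volume]{Non-negative scalar curvature at infinity and simplicial volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
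Let $X$ be a complete oriented Riemannian manifold of dimension $n\geq 3$ with compact boundary and non-negative scalar curvature. We show that the homology class of $\partial X$ has zero simplicial norm in $X$. In particular, if the interior of a compact manifold $W$ carries a complete metric whose scalar curvature is non-negative outside a compact set, then $\partial W$ has zero simplicial volume. No spin structure, bounded geometry or uniform positivity is assumed. As an application, in every dimension $n\geq4$ there are contractible manifolds, including universal covers of closed aspherical manifolds, with no complete metric of non-negative scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in Riemannian geometry is to decide which manifolds carry complete metrics of positive or non-negative scalar curvature. For closed manifolds, obstructions coming from the fundamental group were discovered by Schoen--Yau \cite{SY79} and Gromov--Lawson \cite{GL}, and Rosenberg \cite{Rosenberg} related them to the strong Novikov conjecture. These obstructions are now known without that conjecture. OpenAI \cite{OpenAI2} proved that a closed oriented manifold with positive scalar curvature is rationally inessential, and Ma--Wang--Xie--Yu--Zhu \cite{MWXYZ2} proved that its higher $\widehat A$-genera vanish if its universal cover is spin. A closed manifold with non-negative scalar curvature also has zero simplicial volume \cite{MWXYZ1,OpenAI2}.

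For open manifolds, many known obstructions come from a compact core and allow arbitrary ends \cite{GL,ChodoshLi,WangZhang}. For instance, Jinmin Wang \cite{Wang} showed that a spin surgery $(M\setminus\Omega)\cup N$ on a closed aspherical manifold $M$, with $N$ possibly non-compact, has no complete metric of positive scalar curvature, provided that $\pi_1(\Omega)\to\pi_1(M)$ is trivial and $\pi_1(M)$ satisfies the rational strong Novikov conjecture. Obstructions that come from an end usually require a uniformly positive lower bound; see \cite[Section 7]{GL} and \cite{CWY,CMM}. The reason is that $T^{n-1}\times[0,\infty)$ has a complete metric of positive scalar curvature. Thus the sign of the scalar curvature on an end does not force the fundamental class or the higher index of its cross-section to vanish.

In dimension three there are nevertheless results without uniform positivity, by Jian Wang \cite{JianWang} for contractible manifolds, and by Chodosh--Lai--Xu \cite{CLX} and Lott \cite{Lott} for handlebodies under further geometric hypotheses. For $n\geq4$ we know of no earlier example of a closed $(n-1)$-manifold $\Sigma$ such that $\Sigma\times[0,\infty)$ has no complete metric of positive scalar curvature.

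We prove that the sign alone does restrict the topology of an end, in every dimension. All manifolds below are smooth and oriented, and $\|\Sigma\|$ denotes the simplicial volume of $\Sigma$.

\begin{theorem}\label{thm:tame}
Let $W$ be a compact manifold with boundary, of dimension $n\geq3$. If the interior of $W$ carries a complete metric whose scalar curvature is non-negative outside a compact set, then $\|\partial W\|=0$.
\end{theorem}

For example, no component of $\partial W$ admits a map of non-zero degree to a closed negatively curved manifold. There is no hypothesis on fundamental groups or spin structures, and none on volume growth or on other curvatures.

Theorem \ref{thm:tame} follows from a quantitative statement that allows ends of arbitrary topological type. Write $\|a\|_X$ for the simplicial norm of $a\in H_*(X;\R)$, and $\mathcal N_R(\partial X)$ for the closed $R$-neighborhood of $\partial X$.

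\begin{theorem}\label{thm:main}
Let $X$ be a Riemannian manifold of dimension $n\geq3$ with compact boundary, and let $R\geq2$. Assume that $\mathcal N_R(\partial X)$ is compact and has non-negative scalar curvature. Then
\[
\big\|[\partial X]\big\|_X\leq C_n\,\vol\big(\mathcal N_1(\partial X)\big)\,R^{-\frac{n-2}{2}},
\]
where $C_n$ depends only on $n$. In particular, if $X$ is complete and has non-negative scalar curvature, then $\|[\partial X]\|_X=0$.
\end{theorem}

Example \ref{example} shows that the decay in $R$ cannot be faster than polynomial. In low dimensions we also obtain a geometric description of the ends.

\begin{theorem}\label{thm:yamabe}
Let $Z$ be a complete Riemannian manifold of dimension $4\leq n\leq7$ whose scalar curvature is non-negative outside a compact set. For every $\varepsilon>0$, each compact subset of $Z$ lies in a compact smooth region all of whose boundary components have Yamabe invariant greater than $-\varepsilon$. If $n=4$, these components can be chosen to be connected sums of graph manifolds.
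\end{theorem}

Let us describe the proof. A $\mu$-bubble \cite{Gromov4} in a long band has almost non-negative scalar curvature in the spectral sense. This carries no information unless its area is bounded as well, and the band may have arbitrarily large volume. We bound the area through a conformal change whose volume is controlled by the flux of a semilinear equation near $\partial X$. This change may make the band short. However, it adds a positive gradient term to the scalar curvature, and we construct a barrier for which this term compensates for the lost width. To avoid singular $\mu$-bubbles in high dimensions, we use a smooth graph with a long neck, and twist a surface bundle along the neck by a pseudo-Anosov map. This gives closed $(n+2)$-manifolds whose simplicial volume grows linearly in the length of the neck.

Conformal changes are combined with $\mu$-bubble barriers in work on the positive mass theorem \cite{LUY,BrendleWang}, and our area control is in the spirit of the use of inverse mean curvature flow in \cite{CLX}. The graph equation is a regularized Jang equation, due to Schoen--Yau \cite{SY81}. Its use for stretching a metric follows \cite{OpenAI2,MWXYZ2}. The last step applies Gromov's conjectured integral bound for simplicial volume, proved in the recent preprint \cite{OpenAI1} and stated as Theorem \ref{thm:integral} below. Theorem \ref{thm:yamabe} and all our results for $n\leq4$ are independent of that preprint. The case $n=3$ is included because the proof is the same, and we claim novelty only for $n\geq4$.

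Our first application concerns surgeries. It complements the theorem of \cite{Wang}: here the obstruction comes from the piece that is glued in, and $M$ is arbitrary.

\begin{corollary}\label{cor:surgery}
Let $M$ be a manifold of dimension $n\geq3$ and $\Omega\subset M$ a compact smooth region. Let $N$ be a manifold with $\partial N\cong\partial\Omega$ and $\|[\partial N]\|_N>0$. Then $(M\setminus\operatorname{int}\Omega)\cup_{\partial\Omega}N$ has no complete metric of non-negative scalar curvature. In particular, if $\|\partial\Omega\|>0$, then $M\setminus\Omega$ has no such metric.
\end{corollary}

The second application concerns contractible manifolds. To our knowledge, the earlier examples in dimensions $n\geq4$, such as those in \cite{CWY,CMM}, exclude only uniformly positive scalar curvature.

\begin{corollary}\label{cor:contractible}
For every $n\geq4$ there is a contractible $n$-manifold $Z$ on which every complete metric has negative scalar curvature along some sequence of points tending to infinity. One may take $Z$ to be the interior of a compact manifold. One may also take $Z$ to be the universal cover of a closed aspherical manifold.
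\end{corollary}

In the last statement, the metrics need not be invariant, or even quasi-isometric to an invariant metric.

Section \ref{sec:prelim} collects the facts we use about simplicial volume. In Section \ref{sec:low} we construct the conformal metric and treat dimensions at most seven. Section \ref{sec:all} proves Theorem \ref{thm:main} in all dimensions, and Section \ref{sec:examples} contains the examples.

\section{Preliminaries on simplicial volume and bands}\label{sec:prelim}

Manifolds need not be connected. The letter $C$ denotes positive constants that depend only on $n$, and $f^\pm=\max\{\pm f,0\}$.

\begin{definition}
The \emph{simplicial norm} $\|a\|_X$ of $a\in H_m(X;\R)$ is the infimum of $\sum|c_i|$ over the singular cycles $\sum c_i\sigma_i$ representing $a$. The \emph{simplicial volume} of a closed manifold $\Sigma$ is $\|\Sigma\|=\|[\Sigma]\|_\Sigma$.
\end{definition}

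Continuous maps do not increase the simplicial norm. It is dual to the sup seminorm on bounded cohomology:
\begin{equation}\label{eq:duality}
\|a\|_X=\max\big\{\langle\beta,a\rangle:\ \beta\in H^m_b(X;\R),\ \|\beta\|_\infty\leq1\big\}.
\end{equation}
Moreover $\|\beta\cup\beta'\|_\infty\leq\|\beta\|_\infty\|\beta'\|_\infty$, and closed negatively curved manifolds have positive simplicial volume. See \cite{Gromov82} for these facts.

For a closed manifold $\Sigma$ of dimension $m\geq2$, set
\[
I(\Sigma)=\inf_g\int_\Sigma(\Sc_g^-)^{m/2}\,d\!\vol_g .
\]
Both $I(\Sigma)$ and $\|\Sigma\|$ are additive over components. If $\Sigma$ is connected and $m\geq3$, H\"older's inequality shows that its Yamabe invariant satisfies
\begin{equation}\label{eq:sigma}
\sigma(\Sigma)\geq-I(\Sigma)^{2/m}.
\end{equation}

\begin{theorem}\label{thm:integral}
For each $m\geq2$ there is $a_m>0$ such that $I(\Sigma)\geq a_m\|\Sigma\|$ for every closed oriented $m$-manifold $\Sigma$.
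\end{theorem}

For $m=2$ this follows from the Gauss--Bonnet theorem. For $m=3$ it follows from \eqref{eq:sigma} and Perelman's work, by which $\sigma(\Sigma)=-6(v_3\|\Sigma\|)^{2/3}$ for connected $\Sigma$ with $\|\Sigma\|>0$. Here $v_3\|\Sigma\|$ is the total volume of the hyperbolic pieces of $\Sigma$; see \cite[Section 93]{KL}. The general case is due to OpenAI \cite{OpenAI1}.

\begin{lemma}\label{lem:spectral}
Let $(\Sigma,g)$ be a closed manifold of dimension $m\geq2$ and $V\geq0$ a continuous function. If $\int_\Sigma 2|d\xi|^2+(\Sc_g+V)\xi^2\geq0$ for all smooth $\xi$, then $I(\Sigma)\leq\int_\Sigma V^{m/2}$.
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ is connected and, by approximating from above, that $V$ is smooth. For $m=2$, take $\xi=1$ and use $I(\Sigma)=4\pi\chi(\Sigma)^-$. For $m\geq3$, the operator $-\frac{4(m-1)}{m-2}\Delta+\Sc_g+V$ is non-negative. Let $\varphi>0$ be its first eigenfunction. The metric $\varphi^{4/(m-2)}g$ has scalar curvature at least $-V\varphi^{-4/(m-2)}$ and volume form $\varphi^{2m/(m-2)}d\!\vol_g$. The claim follows.
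\end{proof}

The following notion links the two halves of the proof.

\begin{definition}\label{def:band}
An \emph{admissible band} consists of a compact Riemannian $n$-manifold $(Y,g)$, a decomposition $\partial Y=\partial_-Y\sqcup\partial_+Y$ into unions of components, and two functions:
\begin{enumerate}
\item a smooth function $h$ on the interior of $Y$ which tends to $+\infty$ at $\partial_-Y$, tends to $-\infty$ at $\partial_+Y$, and satisfies
\begin{equation}\label{eq:band}
\Sc_g+\tfrac78h^2-2|dh|\geq-1;
\end{equation}
\item a smooth function $\theta\colon Y\to[0,1]$ equal to $1$ near $\partial_-Y$ and to $0$ near $\partial_+Y$.
\end{enumerate}
Its \emph{cost} is the finite number
\begin{equation}\label{eq:cost}
A=\int_Y\big(|d\theta|+(1-\theta)h^++\theta h^-\big)\,d\!\vol_g.
\end{equation}
\end{definition}

\section{Non-negative scalar curvature in low dimensions}\label{sec:low}

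In this section we prove Theorem \ref{thm:yamabe}, and Theorem \ref{thm:main} for $n\leq7$. The main step is the following proposition, which holds in every dimension $n\geq3$.

\begin{proposition}\label{prop:conformal}
Let $X$ and $R$ be as in Theorem \ref{thm:main}. There is a compact region $Y\subset X$ which, after a conformal change of the metric, is an admissible band with $\partial_-Y=\partial X$ and cost
\[
A\leq C\vol\big(\mathcal N_1(\partial X)\big)R^{-\frac{n-2}2}.
\]
\end{proposition}

\begin{proof}
Let $g$ be $16$ times the given metric, and let $d_0$ be the $g$-distance to $\partial X$. By smoothing $\frac34d_0$ we obtain a smooth function $r$ on $\{d_0<4R\}$ with $|dr|\leq1$ and $d_0/2\leq r\leq d_0$. Choose regular values $r_0\in(1,\frac32)$ and $D\in(\frac32R,2R)$ of $r$. Then $D>3$.

Let $Y$ be the union of the components of $\{r\leq D\}$ that meet $\partial X$. It is compact and has $\Sc_g\geq0$. We put $\partial_-Y=\partial X$ and $\partial_+Y=Y\cap\{r=D\}$. From now on we work on $Y$, and we set
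\[
V_0=\vol_g\{r\leq2\}\leq4^n\vol\big(\mathcal N_1(\partial X)\big).
\]

\medskip\noindent\textbf{Step 1: the conformal factor.}
For $t\geq0$ define
\[
P(r,t)=\frac{t^{\frac{n+1}{n-2}}}{1+r\,t^{\frac2{n-2}}}.
\]
This function is $C^1$ and increasing in $t$. Since $\frac{n+1}{n-2}\leq4$, it satisfies $P(r,2t)\leq16P(r,t)$, and $P(r,t)\leq8t$ for $t\leq2$. On $Y_0=\{r\geq r_0\}$ consider the problem
\begin{equation}\label{eq:flux}
\Delta u_0=D^{-1/2}P(r,u_0),\qquad u_0=2\ \text{ on }\{r=r_0\},\qquad\partial_\nu u_0=0\ \text{ on }\partial_+Y.
\end{equation}
The constants $0$ and $2$ are a subsolution and a supersolution, so there is a solution with $0\leq u_0\leq2$. Every component of $Y_0$ meets $\{r=r_0\}$. The strong maximum principle and the Hopf lemma therefore give $u_0>0$ on $Y_0$, and $u_0$ is smooth up to the boundary.

Let $\eta$ be a cut-off function with $\eta=1$ on $\{r\leq\frac32\}$, $\eta=0$ on $\{r\geq2\}$ and $|d\eta|\leq3$. Testing \eqref{eq:flux} with $u_0-2\eta$ gives
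\[
\int_{Y_0}\langle du_0,du_0-2d\eta\rangle\leq2\int_{Y_0}\eta\,P(r,u_0)\leq CV_0,
\]
and hence $\int_{Y_0}|du_0|^2\leq CV_0$. Testing with $1-\eta$ then gives
\[
D^{-1/2}\int_{Y_0}(1-\eta)P(r,u_0)=\int_{Y_0}\langle du_0,d\eta\rangle\leq CV_0.
\]
Thus $\int_{Y_0}P(r,u_0)\leq CV_0D^{1/2}$.

Choose a smooth concave function $\Theta$ with $\Theta(t)=t$ for $t\leq\frac12$ and $\Theta(t)=1$ for $t\geq\frac32$. Let $u=\Theta(u_0)$ on $Y_0$ and $u=1$ on $\{r\leq r_0\}$. Then $u$ is smooth and positive on $Y$. On $Y_0$ we have $u_0/2\leq u\leq u_0$ and $\Delta u\leq\Delta u_0$. Define
\[
\lambda=u^{\frac1{n-2}},\qquad s_-=\lambda r+\frac{\chi(r)}{\lambda},\qquad s_+=\lambda(D-r),
\]
where $\chi$ is smooth, $\chi(0)=0$, $\chi=1$ on $[1,\infty)$ and $0\leq\chi'\leq2$. On $\{r\geq1\}$ we have $P(r,u)=\lambda^n/s_-$. Therefore
\begin{equation}\label{eq:u}
\Delta u\leq16D^{-1/2}\frac{\lambda^n}{s_-}\qquad\text{and}\qquad\int_{\{r\geq1\}}\frac{\lambda^n}{s_-}\,d\!\vol_g\leq CV_0D^{1/2}.
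\end{equation}

\medskip\noindent\textbf{Step 2: the scalar curvature.}
Let $\hat g=\lambda^2g=(u^{1/2})^{4/(n-2)}g$ and $y=|d\log\lambda|_{\hat g}$. The formula for a conformal change reads
\[
\Sc_{\hat g}=\lambda^{-2}\Big(\Sc_g-\frac{4(n-1)}{n-2}\frac{\Delta u^{1/2}}{u^{1/2}}\Big)
=\lambda^{-2}\Sc_g+(n-1)(n-2)y^2-\frac{2(n-1)}{n-2}\frac{\Delta u}{\lambda^n}.
\]
Since $\Sc_g\geq0$ and $n\geq3$, the first inequality in \eqref{eq:u} gives
\begin{equation}\label{eq:Schat}
\Sc_{\hat g}\geq2y^2-\frac{64\,D^{-1/2}}{s_-}.
\end{equation}

\medskip\noindent\textbf{Step 3: the barrier.}
The function $s_\pm$ is positive in the interior of $Y$ and vanishes exactly on $\partial_\pm Y$. We have $\lambda|dr|_{\hat g}\leq1$, and $\lambda=1$ wherever $\chi(r)\neq1$. Hence
\begin{equation}\label{eq:s}
|ds_\pm|_{\hat g}\leq3+s_\pm y,\qquad s_-+s_+=\lambda D+\frac{\chi(r)}\lambda\geq D^{1/2}.
\end{equation}
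The second inequality holds however small $\lambda$ is. It replaces a lower bound for the width of $(Y,\hat g)$. Set
\[
h=\frac{48}{s_-}-\frac{48}{s_+},\qquad p=\frac{48}{s_-}+\frac{48}{s_+}.
\]
The first inequality in \eqref{eq:s} gives $|dh|_{\hat g}\leq py+\frac1{16}p^2$, so that
\[
2|dh|_{\hat g}\leq2y^2+\tfrac58p^2.
\]
We also have $64D^{-1/2}/s_-\leq\frac43D^{-1/2}p\leq\frac18p^2+4/D$. Combined with \eqref{eq:Schat}, these yield
\[
\Sc_{\hat g}-2|dh|_{\hat g}\geq-\tfrac34p^2-4/D.
\]
By the second inequality in \eqref{eq:s},
\[
p=|h|+\frac{96}{\max\{s_-,s_+\}}\leq|h|+192D^{-1/2}.
\]
Thus there is an absolute constant $c>0$ with
\begin{equation}\label{eq:almost}
\Sc_{\hat g}+\tfrac78h^2-2|dh|_{\hat g}\geq-c/D.
\end{equation}

\medskip\noindent\textbf{Step 4: the cost.}
Choose $\theta$ with $\theta=1$ on $\{r\leq\frac12\}$, $\theta=0$ on $\{r\geq1\}$ and $|d\theta|\leq3$. On $\{r\leq1\}$ we have $\hat g=g$, $s_-\geq r$ and $s_+\geq2$. So the integrand in \eqref{eq:cost} is bounded there by an absolute constant. On $\{r\geq1\}$ it equals $h^+\leq48/s_-$. Since $d\!\vol_{\hat g}=\lambda^nd\!\vol_g$, the second inequality in \eqref{eq:u} shows that the integral \eqref{eq:cost} for $(\hat g,h,\theta)$ is at most $CV_0D^{1/2}$.

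Finally, replace $\hat g$ by $(c/D)\hat g$ and $h$ by $(D/c)^{1/2}h$. This turns \eqref{eq:almost} into \eqref{eq:band} and multiplies the integral \eqref{eq:cost} by $(c/D)^{(n-1)/2}$. We obtain $A\leq CV_0D^{-(n-2)/2}$, which proves the proposition.
\end{proof}

\begin{lemma}\label{lem:bubble}
Let $Y$ be an admissible band of dimension $3\leq n\leq7$ and cost $A$. There is a closed hypersurface $\Sigma$ in the interior of $Y$, possibly empty, such that $\partial_-Y\sqcup\Sigma$ bounds a compact region and $I(\Sigma)\leq A$.
\end{lemma}

\begin{proof}
Consider the functional
\[
\mathcal A(U)=\operatorname{area}(\partial U\setminus\partial_-Y)-\int_Y(1_U-\theta)h
\]
on the sets $U$ of finite perimeter that contain a neighborhood of $\partial_-Y$ and avoid a neighborhood of $\partial_+Y$. Since $h\to\pm\infty$ at $\partial_\mp Y$ and $n\leq7$, there is a minimizer $U$, and $\Sigma=\partial U\setminus\partial_-Y$ is a smooth closed hypersurface in the interior of $Y$; see \cite[Proposition 2.1]{Zhu} or \cite[Section 3]{ChodoshLi}.

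By the coarea formula, the average of $\mathcal A(\{\theta>t\})$ over $t\in(0,1)$ is $\int_Y|d\theta|$. Hence
\[
\operatorname{area}(\Sigma)\leq\int_Y|d\theta|+\int_Y(1_U-\theta)h\leq A.
\]
With respect to the outer normal $\nu$ of $U$, the mean curvature of $\Sigma$ is $h$. The second variation formula gives $\int_\Sigma|d\xi|^2\geq\int_\Sigma(|\II|^2+\Ric(\nu,\nu)+\partial_\nu h)\xi^2$. By the Gauss equation and \eqref{eq:band},
\[
\int_\Sigma2|d\xi|^2+\Sc_\Sigma\,\xi^2\geq\int_\Sigma\big(\Sc_g+|\II|^2+h^2+2\partial_\nu h\big)\xi^2\geq-\int_\Sigma\xi^2.
\]
Lemma \ref{lem:spectral} with $V=1$ gives $I(\Sigma)\leq\operatorname{area}(\Sigma)\leq A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $n\leq7$]
Apply Lemma \ref{lem:bubble} to the band of Proposition \ref{prop:conformal}. The hypersurface $\Sigma$ is homologous to $\partial X$. By Theorem \ref{thm:integral},
\[
\|[\partial X]\|_X\leq\|\Sigma\|\leq I(\Sigma)/a_{n-1}\leq C\vol\big(\mathcal N_1(\partial X)\big)R^{-\frac{n-2}2}.\qedhere
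\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:yamabe}]
Choose a compact smooth region $U_0$ which contains the given compact set and outside which $\Sc\geq0$. Apply Proposition \ref{prop:conformal} and Lemma \ref{lem:bubble} to $X=Z\setminus\operatorname{int}U_0$, with $R$ large. We obtain a compact region containing $U_0$ whose boundary $\Sigma$ has $I(\Sigma)$ as small as we wish. The first assertion follows from \eqref{eq:sigma}.

If $n=4$, then $\|\Sigma\|\leq I(\Sigma)/a_3$ is also as small as we wish. The volumes of complete hyperbolic $3$-manifolds have a positive lower bound. So for large $R$ the geometric decomposition of $\Sigma$ has no hyperbolic piece, and each component of $\Sigma$ is a connected sum of graph manifolds.
\end{proof}

\section{Non-negative scalar curvature in all dimensions}\label{sec:all}

For $n\geq8$ the minimizer in Lemma \ref{lem:bubble} may be singular. We use instead a smooth graph of prescribed mean curvature. For a function $F$ on a Riemannian manifold $(M,g)$, write
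\[
w=(1+|dF|^2)^{-1/2},\qquad v=w\nabla F,\qquad g_F=g+dF^2.
\]
Then $|v|<1$, $|dF|_{g_F}<1$, and
\begin{equation}\label{eq:volform}
d\!\vol_{g_F}=w^{-1}d\!\vol_g\leq\big(1+v(F)\big)\,d\!\vol_g .
\end{equation}
The next lemma is a variant of the construction in \cite{SY81}.

\begin{lemma}\label{lem:graph}
Let $(M,g)$ be a closed manifold and $h\in C^\infty(M)$. Let $\kappa\colon\R\to\R$ be smooth, with $\kappa(0)=0$ and $\inf\kappa'>0$. Then the equation
\begin{equation}\label{eq:jang}
\dv v=\kappa(F)-h
\end{equation}
has a smooth solution $F$ with $|\kappa(F)|\leq\max|h|$. For all smooth $\xi$,
\begin{equation}\label{eq:graph}
\int_M\big(2|d\xi|_{g_F}^2+\Sc_{g_F}\xi^2\big)\,d\!\vol_{g_F}\geq\int_MQ\,\xi^2\,d\!\vol_{g_F},
\end{equation}
where $Q=\Sc_g+(\kappa(F)-h)^2-2|dh|_g$.
\end{lemma}

\begin{proof}
Identify $(M,g_F)$ with the graph of $F$ in $M\times\R$. Its upward unit normal is $\nu=-v+w\partial_t$, and its mean curvature is $-H$, where $H=\dv v$. Since $\partial_t$ is a Killing field, the function $w=\langle\nu,\partial_t\rangle$ satisfies the Jacobi equation
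\begin{equation}\label{eq:jacobi}
w^{-1}\Delta_{g_F}w=-|\II|^2-\Ric(\nu,\nu)-v(H).
\end{equation}
For a solution of \eqref{eq:jang} we have
\begin{equation}\label{eq:vH}
v(H)=\kappa'(F)\,w|dF|^2-v(h)\geq\kappa'(F)\,w|dF|^2-|dh|.
\end{equation}

Evaluating \eqref{eq:jang} at the extrema of $F$ gives $|\kappa(F)|\leq\max|h|$. At a maximum of $|dF|$, the function $w$ has a minimum. There \eqref{eq:jacobi} and \eqref{eq:vH} give $\kappa'(F)w|dF|^2\leq|dh|+|\Ric|$, which bounds $|dF|$. These bounds are uniform when $h$ is replaced by $th$ with $t\in[0,1]$. The equation is then uniformly elliptic, and the standard H\"older and Schauder estimates \cite{GT} bound all derivatives. The linearization is invertible because $\kappa'>0$. The continuity method, starting from $F=0$ at $t=0$, yields a solution.

The Gauss equation, \eqref{eq:jacobi} and \eqref{eq:vH} give
\[
\Sc_{g_F}-2w^{-1}\Delta_{g_F}w=\Sc_g+|\II|^2+H^2+2v(H)\geq Q.
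\]
Integration by parts in the metric $g_F$ shows that $-\int\xi^2w^{-1}\Delta w\leq\int|d\xi|^2$. This proves \eqref{eq:graph}.
\end{proof}

\begin{proposition}\label{prop:area}
Every admissible band $Y$ of dimension $n\geq3$ and cost $A$ satisfies $\|[\partial_-Y]\|_Y\leq CA$.
\end{proposition}

\begin{proof}
\textbf{Step 1: closing up the band.}
Let $Y'$ be a copy of $Y$ with the opposite orientation, and form the closed manifold
\[
M=Y\cup\big(\partial Y\times[-1,1]\big)\cup Y'.
\]
Extend the metrics of $Y$ and $Y'$ to a smooth metric $g$ on $M$. Copy $h$ and $\theta$ to $Y'$, and extend $\theta$ to be locally constant on $\partial Y\times[-1,1]$. Set $\Sigma_\pm=\partial_\pm Y\times\{0\}$. These hypersurfaces divide $M$ into two halves $M_1\supset Y$ and $M_2\supset Y'$. The folding map $q\colon M\to Y$ takes $[\Sigma_-]$ to $\pm[\partial_-Y]$.

Fix $\rho>0$, smaller than the injectivity radius of $M$, such that for every $x_0\in\Sigma_\pm$ the ball $B_\rho(x_0)$ lies in $\partial_\pm Y\times[-1,1]$ and $\Delta\, d(\cdot,x_0)^2\leq4n$ on it.

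Next we truncate $h$. Let $k$ be a smooth convex function with $k(t)=1$ for $t\leq\frac12$ and $k(t)=t$ for $t\geq\frac32$. For $T>0$ put
\[
h_T=\frac{T\operatorname{sign}h}{k(T/|h|)}.
\]
Then $h_T=h$ where $|h|\leq\frac23T$, and $h_T=\pm T$ where $\pm h\geq2T$. So $h_T$ extends smoothly to $M$, with the value $\pm T$ on $\partial_\mp Y\times[-1,1]$. At a point of $Y\cup Y'$ where $h_T\neq h$, we have $\frac23T\leq|h_T|\leq|h|$ and $|dh_T|\leq(h_T/h)^2|dh|$. By \eqref{eq:band}, at such a point
\[
2|dh_T|-\tfrac78h_T^2\leq(h_T/h)^2(\Sc_g+1)\leq|\Sc_g|+1.
\]
Fix $T>1+2n/\rho$ so large that $T^2\geq36\max_M|\Sc_g|$, and write $h$ for $h_T$ from now on. Then
\begin{equation}\label{eq:closed}
\Sc_g+h^2-2|dh|\geq-1\ \text{ on }M,\qquad\int_M\big(|d\theta|+(1-\theta)h^++\theta h^-\big)\leq2A.
\end{equation}

\medskip\noindent\textbf{Step 2: a long neck.}
Let $L\geq2T+1$ be an integer. Below, $O(1)$ denotes a quantity that is bounded independently of $L$; the bound may depend on the data of Step 1. Choose a smooth odd function $\kappa$ with
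\[
\kappa'\geq L^{-2},\qquad\kappa(t)=t/L^2\ \text{ for }|t|\leq L,\qquad\kappa(L+1)>T.
\]
Let $F$ be given by Lemma \ref{lem:graph}. Then $|\kappa(F)|\leq T$, so $|F|<L+1$. We claim:
\begin{enumerate}
\item[(a)] $F\geq L$ on $\Sigma_-$ and $F\leq-L$ on $\Sigma_+$;
\item[(b)] $\vol_{g_F}(M)\leq4LA+O(1)$ and $\vol_{g_F}\{|F|>L\}=O(1)$;
\item[(c)] $Q^-\leq2$ on $\{|F|\leq L\}$, and $Q^-=O(1)$ on $M$.
\end{enumerate}

For (a), let $x_0\in\Sigma_-$ and consider $b=L-\rho+(\rho^2-d(\cdot,x_0)^2)^{1/2}$ on the closed ball of radius $\rho$ about $x_0$. The vector field $v$ associated with $b$ is $-\nabla d(\cdot,x_0)^2/(2\rho)$, and its divergence is at least $-2n/\rho$. Since $b$ has infinite slope at the boundary, $F-b$ attains its minimum in the open ball. At that point $dF=db$ and $\nabla^2F\geq\nabla^2b$. Hence $\kappa(F)-T\geq-2n/\rho$ there, so $\kappa(F)>1$ and $F>L\geq b$. The minimum is therefore positive, and $F(x_0)\geq b(x_0)=L$. The argument for $\Sigma_+$ is symmetric.

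For (b), let $F_0=(L+1)(2\theta-1)$. Testing \eqref{eq:jang} with $F-F_0$ gives
\[
\int_Mv(F)=\int_Mv(F_0)+\int_Mh\,(F-F_0)-\int_M\kappa(F)(F-F_0),
\]
with integrals taken with respect to $g$. We have
\[
-2(L+1)\theta\leq F-F_0\leq2(L+1)(1-\theta).
\]
So by \eqref{eq:closed} the first two terms on the right add up to at most $4(L+1)A$. The function $-\kappa(F)(F-F_0)$ is at most $4$ where $|F|\leq L$, because $|\kappa(F)|\leq1/L$ there. It is at most $T$ where $|F|>L$, because $|F_0|\leq L+1$. Together with \eqref{eq:volform}, this proves the first bound. For the second, test \eqref{eq:jang} with $(F-L)^+-(F+L)^-$, which has absolute value at most $1$. This gives $\int_{\{|F|>L\}}v(F)\leq2T\vol_g(M)$.

For (c), note that $(\kappa(F)-h)^2\geq h^2-2T/L\geq h^2-1$ on $\{|F|\leq L\}$, and use \eqref{eq:closed}. Everywhere on $M$ we have $Q\geq\Sc_g-2|dh|$.

\medskip\noindent\textbf{Step 3: twisting along the neck.}
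Choose a smooth non-decreasing function $\zeta$ with $\zeta'\leq2$ and $\zeta(t)=\pm L$ for $\pm t\geq L-1$. By (a), $\zeta(F)$ is a constant integer near $\Sigma_-$ and near $\Sigma_+$. Hence
\[
\tau=\zeta(F)\ \text{ on }M_1,\qquad\tau=-\zeta(F)\ \text{ on }M_2
\]
defines a smooth map $\tau\colon M\to\R/\Z$ with $|d\tau|_{g_F}\leq2$. The preimage of a regular value $t_0\neq0$ consists of $2L$ level sets of $F$ in each half. By (a), each of these is homologous to $\Sigma_-$. Their coorientations point towards $\Sigma_-$ in $M_1$ and away from $\Sigma_-$ in $M_2$, so all the signs agree:
\begin{equation}\label{eq:level}
[\tau^{-1}(t_0)]=\pm4L\,[\Sigma_-]\quad\text{in }H_{n-1}(M;\R).
\end{equation}

Fix once and for all a closed hyperbolic $3$-manifold $B$ that fibers over $\R/\Z$. Let $S$ be the fiber and $\phi$ the monodromy. By Moser's theorem we may assume that $\phi$ preserves an area form of total area $1$. Fix a smooth family of metrics $j_t$ on $S$, $t\in\R$, with this area form and with $j_{t+1}=\phi^*j_t$. It defines a metric on the fibers of $B$.

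Let $\pi\colon E\to M$ be the pullback of $B\to\R/\Z$ by $\tau$, and let $\pi'\colon E\to B$ be the natural map. Then $E$ is a closed oriented $(n+2)$-manifold. In the local product charts of $E$, the formula
\[
G=g_F+j_{\tau(x)}
\]
defines a global metric, whose volume form is locally a product. The map $\pi$ is a Riemannian submersion with minimal fibers and integrable horizontal distribution. Therefore \cite[Corollary 9.37]{Besse}
\[
\Sc_G=\Sc_{g_F}+\Sc_{j_\tau}-\tfrac14|d\tau|^2_{g_F}\,|\partial_tj_t|^2_{j_t}\big|_{t=\tau}\geq\Sc_{g_F}-c_0,
\]
where $c_0\geq0$ is an absolute constant. Given $\xi\in C^\infty(E)$, let $\bar\xi(x)$ be its $L^2$-norm on the fiber over $x$. Then $\bar\xi$ is Lipschitz, and $|d\bar\xi|^2_{g_F}$ is at most the fiber integral of $|d\xi|_G^2$. Applying \eqref{eq:graph} to $\bar\xi$ gives
\[
\int_E2|d\xi|_G^2+(\Sc_G+Q^-+c_0)\xi^2\geq0.
\]
By Lemma \ref{lem:spectral}, (b) and (c),
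\begin{equation}\label{eq:upper}
I(E)\leq\int_M(Q^-+c_0)^{\frac{n+2}2}d\!\vol_{g_F}\leq4LA\,(2+c_0)^{\frac{n+2}2}+O(1).
\end{equation}

\medskip\noindent\textbf{Step 4: the simplicial volume of $E$.}
By \eqref{eq:duality} there are classes $\beta\in H_b^{n-1}(Y;\R)$ and $\omega\in H_b^3(B;\R)$, of seminorm at most $1$, with
\[
\langle\beta,[\partial_-Y]\rangle=\|[\partial_-Y]\|_Y,\qquad\langle\omega,[B]\rangle=\|B\|>0.
\]
A point of $B$ lying over $t_0$ is a regular value of $\pi'$, and $\pi$ maps its preimage diffeomorphically onto $\tau^{-1}(t_0)$. In ordinary cohomology, $\pi'^*\omega$ is $\|B\|$ times the Poincar\'e dual of this preimage. Hence \eqref{eq:level} gives
\begin{equation}\label{eq:lower}
\|E\|\geq\big|\langle\pi'^*\omega\cup\pi^*q^*\beta,[E]\rangle\big|=4L\,\|B\|\,\|[\partial_-Y]\|_Y.
\end{equation}
By Theorem \ref{thm:integral}, $a_{n+2}\|E\|\leq I(E)$. We insert \eqref{eq:upper} and \eqref{eq:lower}, divide by $4L$, and let $L\to\infty$. The result is
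\[
\|[\partial_-Y]\|_Y\leq\frac{(2+c_0)^{(n+2)/2}}{a_{n+2}\|B\|}\,A.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Y\subset X$ be the band of Proposition \ref{prop:conformal}. By Proposition \ref{prop:area},
\[
\|[\partial X]\|_X\leq\|[\partial_-Y]\|_Y\leq CA\leq C\vol\big(\mathcal N_1(\partial X)\big)R^{-\frac{n-2}2}.
\]
If $X$ is complete and $\Sc\geq0$, this holds for every $R\geq2$, so $\|[\partial X]\|_X=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tame} and Corollary \ref{cor:surgery}]
In Theorem \ref{thm:tame}, choose a closed neighborhood of infinity $X\cong\partial W\times[0,1)$ on which $\Sc\geq0$. It is complete, and $\|[\partial X]\|_X=\|\partial W\|$. Now apply Theorem \ref{thm:main}. For Corollary \ref{cor:surgery}, apply Theorem \ref{thm:main} to $X=N$. Its last assertion is the case $N=\partial\Omega\times[0,1)$.
\end{proof}

\section{Contractible manifolds and examples}\label{sec:examples}

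To prove Corollary \ref{cor:contractible} we need homology spheres with positive simplicial volume. They can be assembled from known constructions.

\begin{lemma}\label{lem:spheres}
For every $m\geq3$ there is a compact contractible smooth $(m+1)$-manifold $W$ with $\|\partial W\|>0$.
\end{lemma}

\begin{proof}
\textbf{Case 1: $m=3$.} By \cite{Myers}, a generator of $\pi_1(S^1\times S^2)$ is represented by a knot with hyperbolic complement. Attaching a $2$-handle to $S^1\times D^3$ along this knot gives a contractible manifold. By Thurston's Dehn filling theorem, its boundary is hyperbolic for all but finitely many framings.

For $m\geq4$, every smooth homology $m$-sphere bounds a compact contractible smooth manifold, possibly after connected sum with a homotopy sphere \cite[Theorem 3]{Kervaire}. So in the remaining cases it suffices to find a smooth homology $m$-sphere with positive simplicial volume.

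\textbf{Case 2: $m=4$.} Ratcliffe and Tschantz \cite{RT} construct homology $4$-spheres as $2\pi$-Dehn fillings of a finite-volume hyperbolic $4$-manifold with torus cusps. Such fillings have positive simplicial volume \cite{FM}.

\textbf{Case 3: $m\geq5$.} By \cite{JS}, there is a word-hyperbolic right-angled Coxeter group whose nerve $K$ is a connected orientable pseudomanifold of dimension $m-1$. Let $\Lambda$ be its subgroup of words of even length. It acts properly on the Davis complex, with quotient the suspension $SK$. Hence there is a rational homology equivalence $B\Lambda\to SK$, and $H_m(SK;\Q)\neq0$.

Since $K$ is connected, $\Lambda$ is generated by the involutions $st$, where $s$ and $t$ are adjacent vertices of $K$. Form $\Gamma$ by amalgamating $\Lambda$ with one copy of the alternating group $A_5$ along each of these subgroups of order two. Then $\Gamma$ is perfect and word-hyperbolic, and $B\Lambda\to B\Gamma$ is a rational homology equivalence by the Mayer--Vietoris sequence.

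The plus construction $B\Gamma^+$, the space $SK$, and their homotopy pushout over $B\Lambda$ are simply connected, and the two maps into the pushout are rational homology equivalences. So $B\Gamma^+$ has the rational homotopy type of $SK$, which is that of a wedge of spheres. In particular, some element of $\pi_m(B\Gamma^+)$ has non-zero Hurewicz image in $H_m(B\Gamma;\Q)$.

By Hausmann--Vogel \cite{HV}, for $m\geq5$ every element of $\pi_m(B\Gamma^+)$ is obtained by applying the plus construction to a map $f\colon\Sigma\to B\Gamma$ from a homology $m$-sphere, which may be taken smooth \cite{Kervaire}. We may therefore arrange that $f_*[\Sigma]\neq0$ in $H_m(B\Gamma;\R)$. Every real cohomology class of degree at least two of a word-hyperbolic group is bounded \cite{Mineyev}. Thus $\|\Sigma\|>0$ by \eqref{eq:duality}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:contractible}]
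Let $W$ be given by Lemma \ref{lem:spheres} with $m=n-1$. By Theorem \ref{thm:tame}, its interior has no complete metric with $\Sc\geq0$ outside a compact set. This is the required property.

Davis's reflection construction \cite{Davis}, applied to $W$, gives a closed aspherical smooth $n$-manifold whose universal cover $Z$ is tiled by copies $W_0,W_1,\dots$ of $W$. They can be ordered so that each $W_i$ with $i\geq1$ meets the union of the earlier ones in a contractible subcomplex of $\partial W_i$. The tile $W_i$ retracts onto this subcomplex. By induction, $Z\setminus\operatorname{int}W_0$ retracts onto $\partial W_0$.

Let $U\subset Z$ be any compact smooth region containing $W_0$ in its interior, and let $X=Z\setminus\operatorname{int}U$. Since $\partial X$ is homologous to $\partial W_0$ in $Z\setminus\operatorname{int}W_0$, the retraction takes $[\partial X]$ to $\pm[\partial W_0]$. Hence $\|[\partial X]\|_X\geq\|\partial W\|>0$. By Theorem \ref{thm:main}, every complete metric on $Z$ has negative scalar curvature somewhere on $X$.
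\end{proof}

We close with three warped products that show the limits of Theorem \ref{thm:main}.

\begin{example}\label{example}
For a closed manifold $(\Sigma^{n-1},g_\Sigma)$, the metric $dt^2+f(t)^2g_\Sigma$ has scalar curvature
\[
\frac{\Sc_{g_\Sigma}}{f^2}-2(n-1)\frac{f''}f-(n-1)(n-2)\frac{(f')^2}{f^2}.
\]
\begin{enumerate}
\item Let $\Sigma$ be a flat torus and $f=t^{1/n}$. Then $\Sigma\times[1,\infty)$ is complete, with $\Sc=\frac{n-1}{nt^2}>0$. So the class $[\partial X]$ need not vanish, even when $X$ is aspherical, although its norm does.

\item Let $\Sigma$ be hyperbolic and $f=t$. Then $\Sigma\times[1,\infty)$ is complete, with $\Sc=-2(n-1)(n-2)/t^2$. So the hypothesis $\Sc\geq0$ cannot be replaced by quadratic decay of $\Sc^-$.

\item Let $\Sigma$ be hyperbolic, and let $f_1\colon(0,t_1)\to(0,1)$ be the increasing solution of $(f_1')^2=f_1^{2-n}-1$ with $f_1(0^+)=0$. Near $0$, it is comparable to $t^{2/n}$. For large $\ell$, the function $f(t)=\ell f_1(t/\ell)$ defines a scalar-flat metric on $X=\Sigma\times[1,\ell t_1)$. Theorem \ref{thm:main} applies with $R$ comparable to $\ell$, while $\vol(\mathcal N_1(\partial X))$ is comparable to $\ell^{(n-1)(n-2)/n}$ and $\|[\partial X]\|_X=\|\Sigma\|>0$. So the exponent $\frac{n-2}2$ cannot be replaced by any number larger than $\frac{(n-1)(n-2)}n$.
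\end{enumerate}
\end{example}

\end{document}
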